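\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=28mm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathcal F}
\newcommand{\p}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\Om}{\Omega}
\newcommand{\dimH}{\dim_{\mathcal H}}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Sharp partial regularity of free boundaries]{Sharp partial regularity of free boundaries\\ in optimal transportation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{35J96, 35R35, 49Q22}
\keywords{Optimal transportation, Monge--Amp\`ere equation, free boundary, singular set}

\begin{abstract}
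We study the free boundary in optimal partial transport between two separated domains of $\R^n$, neither of which is assumed convex. For a $C^3$ target, we prove that outside a closed set of Hausdorff dimension at most $n-\frac32$ the free boundary is $C^{1,1-\eps}$ if the densities are continuous, and $C^{2,\alpha}$ if they are $C^\alpha$. Examples with smooth domains show that the number $n-\frac32$ is optimal.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Om,\Om^*\subset\R^n$, $n\ge2$, be bounded open sets whose closures are strictly separated by a hyperplane. Let $f\in C(\overline\Om)$ and $g\in C(\overline{\Om^*})$ be positive, and fix
\[
0<m\le\min\Big\{\int_\Om f,\ \int_{\Om^*}g\Big\}.
\]
The optimal partial transport problem is to minimise $\int\frac12|x-y|^2\,d\gamma$ among all nonnegative measures $\gamma$ on $\Om\times\Om^*$ of mass $m$ whose marginals are at most $f\,dx$ and $g\,dy$. The minimiser is unique \cite{CM}. It moves all the mass in an open set $U\subset\Om$, the interior of the support of its first marginal in $\Om$, and no other mass. The \emph{free boundary} is $\F=\p U\cap\Om$.

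Caffarelli and McCann \cite{CM} proved that $\F$ is always a semiconcave Lipschitz graph, and that it is $C^{1,\alpha'}$ when the domains are strictly convex. Figalli \cite{F} and Indrei \cite{I} treated overlapping convex domains. Chen, Liu and Wang \cite{CLW} obtained $C^{2,\alpha}$ regularity for uniformly convex $C^2$ domains and $C^\alpha$ densities. For non-convex targets, the higher regularity results known to us rely on flat faces. In particular Chen, Li and Liu \cite{CLL} showed that for a polygonal target in the plane $\F$ is smooth away from finitely many points; see also \cite{MR} and the introduction of \cite{CLLLW} for polygonal and polyhedral targets.

In this paper we remove convexity altogether, in every dimension.

\begin{theorem}\label{main}
Assume that $\Om^*$ has $C^3$ boundary. Then there is a relatively closed set $\Sigma\subset\F$ with
\[
\dimH\Sigma\le n-\tfrac32
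\]
such that $\F\setminus\Sigma$ is locally a $C^{1,1-\eps}$ hypersurface for every $\eps\in(0,1)$. If $f,g\in C^\alpha$ for some $\alpha\in(0,1)$, then $\F\setminus\Sigma$ is locally $C^{2,\alpha}$. If $f,g$ and $\p\Om^*$ are $C^\infty$, so is $\F\setminus\Sigma$.
\end{theorem}

Nothing is assumed about $\p\Om$. The creases of a semiconcave hypersurface have dimension at most $n-2$, and in view of \cite{CLL} one might expect that bound for $\Sigma$. It is false, and the bound in Theorem \ref{main} is attained.

\begin{theorem}\label{sharp}
For every $n\ge2$ there are $C^\infty$ domains $\Om,\Om^*$, positive continuous densities and a mass $m$ as above, such that the set of points near which $\F$ is not $C^{1,1/2}$ has Hausdorff dimension $n-\frac32$. For every $\eps>0$ there is such an example with H\"older continuous densities in which this set has dimension greater than $n-\frac32-\eps$.
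\end{theorem}

The H\"older exponent in the second statement depends on $\eps$. We do not determine the best bound for a fixed exponent, or for $C^\infty$ densities.

For the complete transport problem, global regularity on convex domains is due to Caffarelli \cite{C92,C96}, with sharper forms in \cite{CLW1,CT}. On non-convex domains the optimal map is regular outside a closed null set \cite{FK,DF}. Chen, Li, Li, Liu and Wu \cite{CLLLW} recently proved that for smooth data this set has dimension at most $n-1$. These interior results give no information on $\F$, which is itself an $(n-1)$-dimensional set across which the gradient of the potential jumps. The boundary $\eps$-regularity theorems of \cite{CF,MO} do not apply either, since they assume that both boundaries are at least $C^{1,\alpha}$.

Convexity enters \cite{CLW} in two ways. It makes the Monge--Amp\`ere measure doubling, so that sub-level sets can be normalised, and it yields obliqueness, which means that the transport segments issuing from $\F$ meet $\p\Om^*$ transversally. Without convexity we estimate instead how often these properties can fail.

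The proof has two parts. The first (\S\ref{S3} and \S\ref{S4}) gives a pointwise criterion. An oblique point is regular if the sub-level sets of height $h$ of the dual potential, projected along the transport segment and thickened by $h^{1/2}$, have area $o(h^{\frac{n-1}2-\frac16})$. Here we use Caffarelli's tangential estimate \cite{C96} and a variant of the reflection argument of \cite{CLW1,CLW}. The second part (\S\ref{S5}) consists of two Sard-type theorems, neither of which uses the equation. One shows that the non-oblique points have dimension at most $n-\frac32$. Its main ingredient is a third order obstruction to the existence of three nearby segments tangent to $\p\Om^*$. The other gives the same bound for the points where the criterion fails. It rests on a packing by Macbeath regions \cite{Mac,ELR}, a tool already applied to transport singularities in \cite{CLLLW}.

The paper is arranged as follows. In \S\ref{S2} we introduce the potentials and their sub-level sets. In \S\ref{S3} we prove regularity near points with a flat blow-up, and in \S\ref{S4} we produce such a blow-up from the criterion. Theorem \ref{main} is proved in \S\ref{S5} and Theorem \ref{sharp} in \S\ref{S6}.

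\section{Preliminaries}\label{S2}

We write $x=(x',x_n)$ and choose coordinates with $\overline\Om\subset\{x_n<0\}$ and $\overline{\Om^*}\subset\{x_n>0\}$. The inner unit normal of $\Om^*$ is $\nu$. The notation $a\lesssim b$ means $a\le Cb$ with $C$ independent of the scale under consideration, and $a\approx b$ means $a\lesssim b\lesssim a$. Monge--Amp\`ere equations are understood in the sense of Alexandrov, and $\mu_z(G)=|\p z(G)|$. We refer to \cite{Fig} for their standard theory.

\subsection{Potential functions}
By the duality theory of \cite[\S2]{CM}, an admissible $\gamma$ is optimal if and only if there are $\lambda\in\R$ and Lipschitz functions $\varphi,\psi\ge0$ such that
\begin{equation}\label{dual}
\varphi(x)+\psi(y)\ge\lambda-\tfrac12|x-y|^2\quad\text{on }\overline\Om\times\overline{\Om^*},
\end{equation}
equality holds on the support of $\gamma$, and the marginals of $\gamma$ equal $f$ on $\{\varphi>0\}$ and $g$ on $\{\psi>0\}$. For $x\in\R^n$ let
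\[
u(x)=\max_{y\in\overline{\Om^*}}\big\{x\cdot y-\tfrac12|y|^2+\lambda-\psi(y)\big\},\qquad w(x)=\max\{u(x),\tfrac12|x|^2\},
\]
and let $Y(x)$ be the set of maximisers in the first formula. It is upper semicontinuous in $x$. Decreasing $\varphi$ if necessary, we may assume that $\varphi=w-\frac12|x|^2$.

In $\{x_n\le0\}$ we have $\p_n(u-\frac12|x|^2)\ge c>0$. Hence
\[
U=\{x\in\Om:u>\tfrac12|x|^2\},\qquad \F=\{x\in\Om:u=\tfrac12|x|^2\},
\]
and $\F$ is locally a Lipschitz graph over $x'$. Moreover $\gamma=(\mathrm{Id}\times Du)_\#(f\chi_U)$, and
\begin{equation}\label{subd}
\p w(x)=\begin{cases}\conv Y(x),&x\in U,\\ \conv(\{x\}\cup Y(x)),&x\in\F,\\ \{x\},&x\in\Om\setminus\overline U.\end{cases}
\end{equation}

Call $(x,y)$ a \emph{contact pair} if equality holds in \eqref{dual}. For two contact pairs $(x,y)$ and $(\bar x,\bar y)$, inequality \eqref{dual} gives monotonicity and the interior ball property:
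\begin{equation}\label{ball}
(x-\bar x)\cdot(y-\bar y)\ge0,\qquad\text{and}\qquad |x-y|\le|\bar x-y|\quad\text{if }\varphi(\bar x)=0.
\end{equation}

\subsection{Transport segments}
For convex and polygonal targets, versions of the next lemma are in \cite{CM,CLL}.

\begin{lemma}\label{segment}
Let $x_0\in\F$ and $y_0\in Y(x_0)$. Then the open segment from $x_0$ to $y_0$ does not meet $\Om^*$. In particular $y_0\in\p\Om^*$. Moreover $\psi(y_0)>0$.
\end{lemma}

\begin{proof}
Since $\varphi(x_0)=0$, \eqref{dual} shows that $\psi>\psi(y_0)\ge0$ at any point of $\Om^*$ on the open segment. Suppose that there is such a point. Then for small $r$ a cylinder of radius $r$ about a fixed compact subsegment receives mass at least $cr^{n-1}$.

Let $(x_0+\xi,y)$ be a contact pair with $y=(1-t)x_0+ty_0+\zeta$ in this cylinder, $|\zeta|\le r$. By \eqref{ball}, $\xi\cdot(y-y_0)\ge0$ and $\xi\cdot(y-x_0)\ge\frac12|\xi|^2$. Hence $\xi\cdot\zeta\ge\frac12(1-t)|\xi|^2$, and $|\xi|\le Cr$. So the cylinder receives mass at most $Cr^n$, a contradiction.

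If $\psi(y_0)=0$, the same argument with the two domains exchanged shows that the open segment misses $\Om$. This is impossible, as $x_0\in\Om$.
\end{proof}

We call $x_0\in\F$ \emph{oblique} if $Y(x_0)$ is a single point $y_0$ and $(y_0-x_0)\cdot\nu(y_0)\ne0$. By Lemma \ref{segment} this product is then positive.

Fix a closed ball $B\subset\Om$, with interior $B^\circ$. As in \cite{CLLLW}, we localise the dual potential by setting
\[
v(y)=\max_{x\in B}\{x\cdot y-w(x)\}\le\tfrac12|y|^2 .
\]
For $x\in B^\circ$ we have $x\in\p v(y)$ if and only if $y\in\p w(x)$. In particular $v$ is affine on $\p w(x)$, and the graph of $v$ contains no line. Since $Dw$ sends $f\chi_U$ to a measure bounded by $g$, and $Dw(x)=x$ a.e.\ in $\Om\setminus U$,
\begin{equation}\label{upper}
\mu_v\le C\,dy\quad\text{in }\R^n.
\end{equation}

Suppose in addition that $x_0\in\F\cap B^\circ$, $y_0\in Y(x_0)$ and $\p v(y_0)=\{x_0\}$. For $y$ near $y_0$ we then have $\p v(y)\subset B^\circ$, so the convex set $\{x\in\R^n:y\in\p w(x)\}$ equals $\p v(y)$. It shrinks to $x_0$ as $y\to y_0$. Since $\psi>0$ near $y_0$, it follows that
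\begin{equation}\label{eq}
\int_{\p v(G)}f=\int_{G\cap\Om^*}g\qquad\text{for all Borel sets $G$ in a neighbourhood of }y_0.
\end{equation}

\subsection{Sub-level sets}
Let $z\ge0$ be a convex function on $\R^n$ with $z(0)=0$, whose graph contains no line. We work with the symmetric sub-level sets
\[
M_h=M_h[z]=\{y:\ z(y)\le h,\ z(-y)\le h\}.
\]
They are convex bodies, and $M_h\subset M_{th}\subset tM_h$ for $t\ge1$.

By \cite{C92} there is an affine function $L$ with $L(0)=h$ such that the centred sub-level set $S=S_h^c=\{z<L\}$ is bounded and has barycentre $0$. Then $-S\subset nS$, and hence $0\le z\le L\le(n+1)h$ in $S$. If $y\in M_h$, then one of $\pm y$ satisfies $L\ge h$ and so lies in $\overline S$. Therefore
\begin{equation}\label{equiv}
\tfrac1nM_h\subset\overline S\subset n(n+1)M_h .
\end{equation}
After normalising $S$, Alexandrov's maximum principle and the interior gradient bound for convex functions give, for $y\in\p S$ and $0\le t\le1$,
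\begin{equation}\label{alex}
\big((L-z)(ty)\big)^n\le C_n(1-t)|S|\,\mu_z(S),\qquad |S|\,\mu_z(\tfrac12S)\le C_nh^n .
\end{equation}

The following is a form of Caffarelli's geometric decay of sections \cite{C92}. We include a proof because our hypothesis concerns only sets centred at one point.

\begin{lemma}\label{decay}
Suppose that $\mu_z\le\Lambda\,dy$. Then $|M_h|\gtrsim h^{n/2}$. Suppose also that $\mu_z(\frac1{3n}M_h)\ge\Lambda^{-1}|M_h|$ for $0<h\le\bar h$. Then $|M_h|\approx h^{n/2}$ for these $h$, and
\[
2M_h\subset M_{Kh}\quad\text{if }Kh\le\bar h.
\]
All constants, including $K$, depend only on $n$ and $\Lambda$.
\end{lemma}

\begin{proof}
The volume bounds follow from \eqref{equiv} and \eqref{alex}, with $t=0$. By \eqref{alex} again, we can then fix $t\in(0,1)$ such that $(L-z)(ty)\le h/3$ for $y\in\p S$.

Fix a unit vector $e$, and let $r_\pm(h)=\sup\{r:z(\pm re)\le h\}$ and $r=\min\{r_+,r_-\}$. One of the two points of $\p S\cap\R e$, say $y=\sigma se$ with $\sigma=\pm$ and $s>0$, satisfies $L(y)\ge h$. Then $z(ty)>h/2$ and $z(y)\le(n+1)h$, while $s\le Cr(h/2)$ by \eqref{equiv}. Consequently, with $h_j=(2n+2)^jh$, for each $j$ with $h_{j+1}\le\bar h$ there is a sign $\sigma_j$ such that
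\[
r_{\sigma_j}(h_j)\le t\,r_{\sigma_j}(h_{j+1}),\qquad r_{\sigma_j}(h_j)\le Cr(h_j).
\]
One sign occurs at least $N+1$ times among $j=0,\dots,2N$. Its last occurrence gives $Cr(h_{2N})\ge t^{-N}r(h)$. Choose $N$ with $t^{-N}\ge2C$, and take $K=(2n+2)^{2N+1}$.
\end{proof}

\section{$C^{1,1-\eps}$ and $C^{2,\alpha}$ regularity at flat points}\label{S3}

In this section $x_0\in\F\cap B^\circ$ is oblique, $Y(x_0)=\{y_0\}$, and $\p v(y_0)=\{x_0\}$. Let $x_1\in\F$ be close to $x_0$ and let $y_1\in Y(x_1)$. Then $y_1\in\p\Om^*$ is close to $y_0$, and $(y_1-x_1)\cdot\nu(y_1)\ge c>0$. Our constants will be uniform in $(x_1,y_1)$.

A \emph{frame} at $(x_1,y_1)$ is a pair $(T,h)$, where $h>0$ and $T$ is a linear isomorphism which maps $\{y_n=0\}$ onto $\nu(y_1)^\perp$ and satisfies $Te_n=\ell(y_1-x_1)$ with $\ell>0$. Let $T'$ be the restriction of $T$ to $\{y_n=0\}$. The \emph{size} of the frame is
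\[
\kappa=\|T\|+h\|T^{-1}\|+\frac{\|T'\|^2}{\ell}+\ell h\|T^{-1}\|^2 .
\]
The last two terms measure the curvature of $\p\Om^*$ and of $\F$ after rescaling. The frame is \emph{normalised} if $(\det T)^2g(y_1)=h^nf(x_1)$.

In a given frame, the point $y_1+Ty$ has coordinate $y$, and sets such as $\Om^*$ and $\p w(x)$ are described in this coordinate. Put
\[
\tilde v(y)=\frac{v(y_1+Ty)-v(y_1)-x_1\cdot Ty}h\ge0,\qquad \tilde x=\frac{T^t(x-x_1)}h .
\]
Thus $\tilde x\in\p\tilde v(y)$ if and only if $x\in\p v(y_1+Ty)$. If this holds and $x\in\F$, then $w=\frac12|\cdot|^2$ at both $x$ and $x_1$, and Fenchel's equality gives
\begin{equation}\label{bc}
\tilde x_n=\frac{\ell h}2|(T^t)^{-1}\tilde x|^2-\ell\big(\tilde x\cdot y-\tilde v(y)\big).
\end{equation}
The model solution is $v_*(y)=\frac12|y'|^2+\frac12(y_n^+)^2$.

\begin{proposition}\label{flat}
Suppose that there is a sequence of normalised frames at $(x_0,y_0)$ along which $\kappa\to0$, $\tilde v\to v_*$ locally uniformly, and
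\begin{equation}\label{nochord}
\sup\{\diam\p w(x):\ x\in U,\ \p w(x)\cap B_2\ne\emptyset\}\to0
\end{equation}
in frame coordinates. Then $\F$ has the regularity stated in Theorem \ref{main} in a neighbourhood of $x_0$.
\end{proposition}

Condition \eqref{nochord} is needed because $Du$ may have jumps inside $U$, across chords of $\p\Om^*$. We shall iterate the following two properties of a frame:
\begin{itemize}
\item[(A)] $|\tilde v-v_*-b\cdot y'|\le\eps$ in $B_4$, for some $b\in\R^{n-1}$;
\item[(B)] if $x\in U$ and $\p w(x)$ meets $B_1$, then $\p w(x)\subset B_2$.
\end{itemize}
For $\eps\le1$, (A) and $\tilde v\ge0$ imply that $|b|\le\sqrt{2\eps}$ and that $|D\tilde v|\le C$ in $B_3$. Let $\omega$ be a common modulus of continuity of $f$ and $g$.

\begin{lemma}\label{frameeq}
Suppose that a normalised frame of small size $\kappa$ satisfies {\rm(A)} with $\eps\le1$, and {\rm(B)}. Let $\delta=C(\kappa+\omega(C\kappa))$ with $C$ large. Then $\overline{\Om^*}\cap B_2\subset\{y_n\ge-\delta\}$, and
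\begin{equation}\label{approx}
(1-\delta)\chi_{\{y_n>\delta\}}\le\det D^2\tilde v\le1+\delta\ \text{ in }B_1,\qquad |\p_n\tilde v|\le\delta\ \text{ in }B_1\cap\{y_n<-\delta\}.
\end{equation}
\end{lemma}

\begin{proof}
In $B_2$ the set $\Om^*$ is the region above a graph of height at most $C\|T'\|^2/\ell\le\delta$. If $y\in B_1$ and $\tilde x\in\p\tilde v(y)$, then $|Ty|+|x-x_1|\le C\kappa$. So the bounds on the determinant follow from \eqref{eq}.

Suppose also that $y_n<-\delta$. By \eqref{subd}, $x\in U\cup\F$. If $x\in U$, then (B) and \eqref{subd} put $\p w(x)$ in the convex hull of $\overline{\Om^*}\cap B_2$, which does not contain $y$. Hence $x\in\F$, and \eqref{bc} gives $|\tilde x_n|\le C\kappa$.
\end{proof}

\begin{lemma}\label{improve}
Let $z$ be convex in $B_4$, with $z(0)=0$ and $|z-v_*|\le\eps$. Suppose that $z$ satisfies \eqref{approx}, and that $\eps,\delta>0$ are small depending on $n$. Then there are $b\in\R^{n-1}$ and a positive definite matrix $L=\diag(L',l)$, with $\det L=1$ and $\|L-I\|\le C_0(\eps+\delta)$, such that
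\[
|\theta^{-2}z(\theta Ly)-v_*(y)-\theta^{-1}b\cdot y'|\le C_0\theta\eps+C_0\theta^{-2}\delta\qquad\text{for }y\in B_4,\ 0<\theta\le\tfrac1{100}.
\]
Here $C_0$ depends only on $n$.
\end{lemma}

\begin{proof}
On $\overline B_{1/2}$ define
\[
z_+(y)=z(y',|y_n|+2\delta)+\delta|y_n|,\qquad z_-(y)=z(y',|y_n|-2\delta)-2\delta|y_n|.
\]
Both are within $C\delta$ of $z(y',|y_n|)$. By \eqref{approx} and convexity, $\p_nz\ge-\delta$ in $B_{3/4}$. Hence $z_+$ is convex, and $\det D^2z_+\ge1-\delta$. Let $W$ be the convex solution of $\det D^2W=1$ in $B_{1/2}$ with boundary values $z_+$. It is even in $y_n$. Comparison with $(1-\delta)^{-1/n}z_+$ gives $W\ge z_+-C\delta$.

For the opposite bound let $W_1=(1+2\delta)^{1/n}W-C\delta$, with $C$ so large that $W_1<z_-$ on $\p B_{1/2}$. Suppose that $G=\{W_1>z_-\}$ is not empty. For each $p\in\p W_1(G)$, the function $z_--p\cdot y$ attains its minimum over $\overline G$ at a point of $G$. This point is not on $\{y_n=0\}$, because $z_-(y)\le z_-(y',0)-\delta|y_n|$ for $|y_n|<\delta$. On either side of that plane, $z_-$ is convex and $\det D^2z_-\le1+\delta$. Thus $(1+2\delta)|G|\le(1+\delta)|G|$, which is absurd. Using also the bound on $\p_nz$, we conclude that
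\[
|z(y)-W(y',y_n^+)|\le C\delta,\qquad \big|W-\tfrac12|y|^2\big|\le C(\eps+\delta)\qquad\text{in }B_{1/2}.
\]

By the second inequality and the estimates of Pogorelov and Evans--Krylov, all derivatives of $W$ are bounded in $B_{1/8}$. There $W-\frac12|y|^2$ solves a homogeneous linear uniformly elliptic equation with smooth coefficients. So its $C^3(B_{1/16})$ norm is at most $C(\eps+\delta)$. We have $|W(0)|\le C\delta$, and by evenness $\p_nW(0)=0$ and $D^2W(0)$ is block diagonal. The lemma follows from Taylor's formula, with $L=(D^2W(0))^{-1/2}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{flat}]
\emph{Step 1: iteration.} Fix $\theta\le\frac1{100}$ with $C_0\theta\le\frac12\theta^\alpha$; if the densities are only continuous, take $\alpha=\frac12$ here. Let $\eps_0$ be small depending on $\theta$. Fix a frame far along the given sequence. For every $(x_1,y_1)$ close enough to $(x_0,y_0)$, a small perturbation of it is a normalised frame $(T_0,h_0)$ at $(x_1,y_1)$ which has size $\kappa_0\le\eps_0$ and satisfies (A) with $\eps_0$, and (B).

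Suppose that $(T_j,h_j)$ satisfies (A) with $\eps_j,b_j$, and (B). Lemma \ref{frameeq} gives $\delta_j$, and Lemma \ref{improve}, applied to $\tilde v-b_j\cdot y'$, gives $L_j$. The frame $(T_{j+1},h_{j+1})=(\theta T_jL_j,\theta^2h_j)$ is normalised and satisfies (A), with
\begin{equation}\label{rec}
\eps_{j+1}=\tfrac12\theta^\alpha\eps_j+C_0\theta^{-2}\delta_j,\qquad \kappa_{j+1}\le\tfrac12\kappa_j .
\end{equation}
In particular all $\eps_j$ and $\delta_j$ are as small as we wish if $\eps_0$ is small.

To check (B), let $x\in U$ and suppose that $\p w(x)$ meets $B_1$ in the new frame. By (B) for the old frame and \eqref{subd}, it lies in $\{y_n\ge-2\delta_j/\theta\}$ in the new frame. On the part of $B_4$ in this half-space, $\tilde v$ is within $\eps_{j+1}+2\delta_j^2/\theta^2$ of $\frac12|y|^2+b_{j+1}\cdot y'$. So it cannot be affine on a unit segment there. As $\tilde v$ is affine on the convex set $\p w(x)$, (B) follows.

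Thus the iteration continues indefinitely, and $\eps_j,\delta_j\to0$ uniformly in $(x_1,y_1)$. From now on constants may depend on the fixed initial frame. Write $T_j=\theta^jT_0N_j$, where $N_j=L_0\cdots L_{j-1}$. Since $L_j\to I$, we have $\|N_j^{\pm1}\|\le C_\eta\theta^{-\eta j}$ for every $\eta>0$.

\emph{Step 2: $C^{1,1-\eps}$ regularity.} Let $x\in\F$ be close to $x_0$, and let $y\in Y(x)$. If $y=y_1$, then $\tilde x$ is bounded in every frame, so $x=x_1$. Otherwise take the last $j$ for which the coordinate $\tilde y$ of $y$ lies in $B_1$. Then $|\tilde y|\ge\theta/2$ and $\tilde y_n\ge-\delta_j$. By (A), $\tilde x\cdot\tilde y\ge\tilde v(\tilde y)\ge\theta^2/16$. So both $|\tilde x|$ and $|\tilde y|$ are comparable to $1$. Undoing the scaling, we obtain for every $\eps\in(0,1)$
\[
|y-y_1|\le C_\eps|x-x_1|^{1-\eps},\qquad |x-x_1|\le C_\eps|y-y_1|^{1-\eps}.
\]
Hence $u$ is differentiable at the points of $\F$ near $x_0$, and $Du|_\F$ is injective and $C^{1-\eps}$. Since $Du(x)-x$ is normal to $\F$, the free boundary is $C^{1,1-\eps}$. By invariance of domain, $Du$ maps a neighbourhood of $x_0$ in $\F$ onto a neighbourhood of $y_0$ in $\p\Om^*$. So Step 1 applies at every $y_1\in\p\Om^*$ near $y_0$.

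\emph{Step 3: higher regularity.} Let $f,g\in C^\alpha$. Then $\delta_j\lesssim\kappa_j^\alpha$, so $\sum(\eps_j+\delta_j)<\infty$ by \eqref{rec}, and the matrices $N_j^{\pm1}$ are bounded. It follows that $\kappa_j\lesssim\theta^j$, and then that $\eps_j+\delta_j\lesssim\theta^{\alpha j}$. By (A), $v$ is within $C\theta^{(2+\alpha)j}$ of a uniformly convex quadratic polynomial on $\Om^*\cap B_{c\theta^j}(y_1)$. These polynomials converge to a polynomial $P_{y_1}$ with $DP_{y_1}(y_1)=x_1$, $\det D^2P_{y_1}=g(y_1)/f(x_1)$, and
\[
|v-P_{y_1}|\le C|y-y_1|^{2+\alpha}\ \text{ in $\Om^*$ near $y_1$},\qquad C^{-1}I\le D^2P_{y_1}\le CI .
\]
In particular $y_1\mapsto D^2P_{y_1}$ is $C^\alpha$.

Let $y\in\Om^*$ be close to $y_0$, at distance $d$ from its nearest boundary point $y_1$. After quadratic rescaling of $B_d(y)$ to $B_1$, the function $v$ is $Cd^\alpha$-close to $P_{y_1}$. Caffarelli's interior $C^{1,\alpha'}$ and $C^{2,\alpha}$ estimates \cite{C90,Fig} therefore apply to $\det D^2v=g/f(Dv)$. The rescaled difference then solves a linear equation with $C^\alpha$ coefficients, whose right-hand side has $C^\alpha$ norm $O(d^\alpha)$. Schauder's estimate gives
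\[
|D^2v(y)-D^2P_{y_1}|\le Cd^\alpha,\qquad [D^2v]_{C^\alpha(B_{d/4}(y))}\le C .
\]
Hence $v|_{\overline{\Om^*}}$ is $C^{2,\alpha}$ near $y_0$, with positive definite Hessian. So $\F$ is locally the $C^{1,\alpha}$ hypersurface $Dv(\p\Om^*)$, and its normal field $Du(x)-x$ is $C^{1,\alpha}$. Thus $\F$ is $C^{2,\alpha}$.

Finally, on $\p\Om^*$ near $y_0$ we have $y\cdot Dv-v-\frac12|Dv|^2=0$. This boundary condition is oblique, since its derivative with respect to $Dv$ is $y-x$. For smooth data, the Schauder theory for oblique problems \cite[\S6.7]{GT} shows that $v$, and hence $\F$, is $C^\infty$.
\end{proof}

\section{Blow-up analysis}\label{S4}

Let $x_0\in\F\cap B^\circ$ be oblique, with $Y(x_0)=\{y_0\}$. Put
\[
e=y_0-x_0,\qquad z(y)=v(y_0+y)-v(y_0)-x_0\cdot y,\qquad M_h=M_h[z].
\]
By \eqref{subd}, $\{z=0\}$ is the segment $[-e,0]$. Hence $\diam M_h\to0$ as $h\to0$. Let $\pi$ be the projection along $e$ onto $\{y_n=0\}$, and let
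\[
Q_h=\pi\big(M_h+\overline B_{\sqrt h}\big)\subset\R^{n-1}.
\]
The purpose of this section is to prove the following criterion.

\begin{proposition}\label{criterion}
Suppose that
\begin{equation}\label{crit}
|Q_h|=o\big(h^{\frac{n-1}2-\frac16}\big)\quad\text{as }h\to0 .
\end{equation}
Then $\p v(y_0)=\{x_0\}$, and the hypothesis of Proposition \ref{flat} holds.
\end{proposition}

We assume \eqref{crit} throughout the section. For the variable of $z$ we use linear coordinates in which $e=e_n$ and, near $0$,
\[
\Om^*-y_0=\{y_n>\rho(y')\},\qquad|\rho(y')|\le C|y'|^2 .
\]
Up to a fixed linear isomorphism, $\pi(y)=y'$. A block diagonal matrix $\diag(A,\ell)$ with $\ell>0$ now defines a frame at $(x_0,y_0)$. Let
\[
a_h=\diam\pi M_h,\qquad \ell_h=\max\{t:te_n\in M_h\}.
\]
By symmetry and convexity, $|M_h|\approx\ell_h|\pi M_h|$.

\begin{lemma}\label{shape}
We have $a_h=o(h^{1/3})$, $h^{2/3}=o(\ell_h)$, and $\p v(y_0)=\{x_0\}$.
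\end{lemma}

\begin{proof}
As $Q_h$ is convex and contains a ball of radius $c\sqrt h$, we have $a_hh^{(n-2)/2}\lesssim|Q_h|$. By \eqref{upper} and Lemma \ref{decay}, $h^{n/2}\lesssim|M_h|\lesssim\ell_h|Q_h|$. With \eqref{crit}, these give the first two assertions.

Let $x_0+p\in\p v(y_0)$. In the original coordinates,
\[
\tfrac12|x_0+p|^2\le w(x_0+p)=\tfrac12|x_0|^2+p\cdot y_0,
\]
so $p\cdot e\ge\frac12|p|^2$. Then $h\ge z(\ell_he)\ge\frac12\ell_h|p|^2$, which forces $p=0$.
\end{proof}

In particular \eqref{eq} holds. Moreover, for each fixed $R$,
\begin{equation}\label{halfspace}
|\rho(y')|\le CR^2a_h^2=o(\ell_h)\quad\text{for }y\in RM_h .
\end{equation}
So inside $RM_h$ the sets $\Om^*-y_0$ and $\{y_n>0\}$ differ by a set of measure $o(|M_h|)$. All the conclusions of Lemma \ref{decay} therefore hold for small $h$.

\begin{lemma}\label{limits}
For small $h$ there are matrices $T_h=\diag(A_h,\ell_h)$ with $B_c\subset T_h^{-1}M_h\subset B_C$. The functions $z_h=h^{-1}z(T_h\,\cdot)$ are locally uniformly bounded as $h\to0$. Every subsequential limit $z_0$ has the following properties, with constants independent of the subsequence:
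\begin{itemize}
\item[(i)] $\det D^2z_0=c_0\chi_{\{y_n>0\}}$ in $\R^n$, where $c_0\approx1$;
\item[(ii)] $z_0$ is not affine on any segment in $\{y_n\ge0\}$;
\item[(iii)] $z_0(y',0)\le C|y'|^2$ for $|y'|\le c$.
\end{itemize}
\end{lemma}

\begin{proof}
By John's lemma and a rotation, first choose any $T_h$ which preserves $\{y_n>0\}$ and satisfies $B_1\subset T_h^{-1}M_h\subset B_n$. By Lemma \ref{decay}, $|\det T_h|\approx h^{n/2}$, and $z_h\le K^j$ in $B_{2^j}$ once $h$ is small depending on $j$. This gives local boundedness. Property (i) follows from \eqref{eq}, \eqref{halfspace} and the weak continuity of Monge--Amp\`ere measures.

By (i), the graph of $z_0$ contains no line. Suppose that $z_0$ is affine on a segment in $\{y_n\ge0\}$. Move the origin to its midpoint and subtract a supporting affine function there. At least half of any symmetric set about this point lies in the half-space, so Lemma \ref{decay} applies at all heights. The symmetric sub-level sets therefore shrink to a point. But all of them contain the segment. This proves (ii).

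The function $z_h$ vanishes on the segment from $0$ to $-T_h^{-1}(\ell_he_n)$, whose length is between $1$ and $n$. By (ii), the last component of $T_h^{-1}(\ell_he_n)$ is bounded below by a positive constant for small $h$. So the linear map which fixes $\{y_n=0\}$ and sends $e_n$ to $T_h^{-1}(\ell_he_n)$ is bounded, with bounded inverse. Composing $T_h$ with it gives the block diagonal form, and preserves (i) and (ii).

For (iii) we use Pogorelov's estimate in directions along which the right-hand side is constant \cite[Corollary 1.1]{C96}, in the form applied in \cite[\S3]{CLW}. If a convex solution of (i) has affine boundary values on a convex set $S$ with $B_c\subset S\subset B_C$, then its second derivatives in unit directions orthogonal to $e_n$ are bounded in $\frac12S$, in terms of $n,c,C,c_0$. By \eqref{equiv} we may take $S=S_1^c[z_0]$. Since $z_0\ge0=z_0(0)$, (iii) follows.
\end{proof}

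\begin{lemma}\label{chords}
Fix $R>0$. Let $h_k\to0$, and let $x_k\in U$ be such that $C_k=\p w(x_k)-y_0$ meets $RM_{h_k}$. Then $\diam T_{h_k}^{-1}C_k\to0$.
\end{lemma}

\begin{proof}
By the discussion preceding \eqref{eq}, $x_k\to x_0$. Hence $Y(x_k)\to\{y_0\}$, and $C_k\to\{0\}$ by \eqref{subd}. Let $\bar h_k$ be the least $h\ge h_k$ with $C_k\subset2RM_h$. Then $\bar h_k\to0$.

The convex sets $T_{\bar h_k}^{-1}C_k$ are uniformly bounded, and by \eqref{subd} and \eqref{halfspace} they lie in $\{y_n\ge-o(1)\}$. The function $z_{\bar h_k}$ is affine on $T_{\bar h_k}^{-1}C_k$. By Lemma \ref{limits}(ii), the diameters of these sets tend to zero. If $\bar h_k>h_k$, then $C_k$ meets both $\p(2RM_{\bar h_k})$ and $RM_{\bar h_k}$, and the diameter is at least $cR$. So $\bar h_k=h_k$ for large $k$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{criterion}]
We first find a sequence of frames $(T_h,h)$ whose size tends to zero. We have $\|T_h\|\to0$, and $h\|T_h^{-1}\|\to0$ because $z$ is differentiable at $0$. By Lemma \ref{shape}, $\|A_h\|^2/\ell_h\to0$ and $h/\ell_h\to0$. It remains to consider
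\[
\beta(h)=\ell_hh\|A_h^{-1}\|^2 .
\]
Fix a small $\theta>0$. By Lemma \ref{limits}(iii) and compactness, for all sufficiently small $h$ we have $z_h(y',0)\le\theta$ when $|y'|\le c\sqrt\theta$. Hence $\|A_{\theta h}^{-1}A_h\|\le C\theta^{-1/2}$, with $C$ independent of $\theta$. Since $\ell_h|\det A_h|\approx h^{n/2}$, this also gives $\ell_{\theta h}\le C\theta^{1/2}\ell_h$. Therefore
\[
\beta(\theta h)\le C\theta^{1/2}\beta(h)\le\tfrac12\beta(h)
\]
if $\theta$ was chosen small enough. So $\kappa\to0$ along a sequence $h\to0$, and we may assume that $z_h\to z_0$ along it.

Fix $y$ with $y_n<0$, and let $\tilde x\in\p z_h(y)$. By \eqref{subd}, the corresponding point $x$ lies in $U\cup\F$. If $x\in U$, then $\p w(x)$ contains a point of $\overline{\Om^*}$ as well as the point with coordinate $y$. For small $h$ this is excluded by Lemma \ref{chords} and \eqref{halfspace}. Thus $x\in\F$, and \eqref{bc} gives $\tilde x_n\to0$. We conclude that $z_0(y)=z_0(y',0)$ for $y_n\le0$.

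It follows that $Z(y)=z_0(y',|y_n|)$ is convex. If $(p',p_n)\in\p Z(y',0)$, then $(p',|p_n|)\in\p z_0(y',0)$. So $\mu_Z$ does not charge $\{y_n=0\}$, and $\det D^2Z=c_0$ in $\R^n$. By the J\"orgens--Calabi--Pogorelov theorem, $Z$ is a quadratic polynomial. It is even in $y_n$ and has its minimum $0$ at the origin. Hence $z_0(L\,\cdot)=v_*$ for a positive definite matrix $L=\diag(L',l)$.

Since $c_0=\lim(\det T_h)^2g(y_0)/(h^nf(x_0))$ and $c_0(\det L)^2=1$, the frames $(T_hL,h)$ become normalised after multiplying $T_hL$ by scalars tending to $1$. For these frames $\kappa\to0$ and $\tilde v\to v_*$, and \eqref{nochord} follows from Lemma \ref{chords}.
\end{proof}

\section{Dimension of the exceptional set}\label{S5}

We return to the original coordinates.

\subsection{Non-oblique points}

\begin{proposition}\label{nonoblique}
The set of points of $\F$ which are not oblique has Hausdorff dimension at most $n-\frac32$.
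\end{proposition}

\begin{proof}
The set where $\dim\p w(x)\ge2$ has dimension at most $n-2$ \cite{AAC}. At any other $x\in\F$, the set $Y(x)$ lies on a ray from $x$. If it contains two points, then by Lemma \ref{segment} the ray is tangent to $\p\Om^*$ at the nearer one. So it suffices to estimate the projection to the $x$ variable of
\[
\Gamma=\{(x,y):\ x\in\F,\ y\in Y(x),\ (y-x)\cdot\nu(y)=0\}.
\]
By a countable covering, we may work in a small neighbourhood of a fixed pair in $\Gamma$. Let $\Pi$ be the orthogonal projection onto the tangent space of $\p\Om^*$ at that pair. Then $|\Pi\nu|\le\eps$ in the neighbourhood, with $\eps$ as small as we wish. For $P=(x,y)\in\Gamma$ put
\[
r=|y-x|,\quad\tau=\frac{y-x}r,\quad k=\tau\cdot D\nu(y)\tau,\quad\zeta=\Pi(x+y),\quad X=\Pi(\tau+rk\nu).
\]
Since $\p\Om^*$ is $C^3$ and $r\approx1$, these are Lipschitz functions of $P$. The coordinate $\zeta$ is a version of Minty's parametrisation of monotone sets \cite{Mi}.

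\emph{Step 1: two pairs.} Let $\bar P=(\bar x,\bar y)=(x+\Delta x,y+\Delta y)$ be a second pair. Let $p$ and $q$ be the components of $\Delta x$ and $\Delta y$ orthogonal to $\tau$ and $\nu=\nu(y)$, and set
\[
s=\tau\cdot\Delta y,\qquad a=|p|+|q|,\qquad d=|\Delta x|+|\Delta y|.
\]
By \eqref{ball},
\[
E(P,\bar P):=\tfrac12|y-\bar x|^2-\tfrac12|y-x|^2=\tfrac12|\Delta x|^2-r\tau\cdot\Delta x\ge0 .
\]
Also $E(P,\bar P)+E(\bar P,P)=\Delta x\cdot\Delta y$. In particular $\tau\cdot\Delta x=O(d^2)$. The tangency conditions at $P$ and $\bar P$ give
\[
\nu\cdot\Delta x=\nu\cdot\Delta y+(\nu(\bar y)-\nu)\cdot(\bar y-\bar x).
\]
Taylor's formula for $\p\Om^*$ and the expression for $E$ now yield, in this order,
\begin{equation}\label{expand}
\begin{aligned}
\nu\cdot\Delta y&=-\tfrac12ks^2+O(ad+d^3),\\
\nu\cdot\Delta x&=rks+O(a+d^2),\\
\tau\cdot\Delta x&=\tfrac12rk^2s^2+O(ad+d^3+\Delta x\cdot\Delta y).
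\end{aligned}
\end{equation}
Insert these in $\Delta x\cdot\Delta y=p\cdot q+s\,\tau\cdot\Delta x+(\nu\cdot\Delta x)(\nu\cdot\Delta y)$. The terms in $s^3$ cancel, and for small $d$ we get
\[
0\le\tfrac12\Delta x\cdot\Delta y\le p\cdot q+C(ad^2+d^4).
\]
Since $|p|^2+|q|^2=|p+q|^2-2p\cdot q$, it follows that
\begin{equation}\label{two}
a\lesssim|p+q|+d^2,\qquad 0\le E(P,\bar P)\le\Delta x\cdot\Delta y\lesssim(a+d^2)^2 .
\end{equation}

By \eqref{expand} we also have $d\lesssim|s|+a$, and
\[
\Delta\zeta=sX+\Pi(p+q)+O(\eps a+d^2).
\]
For small $\eps$, $|tX+\Pi\xi|\gtrsim|t|+|\xi|$ whenever $\xi\perp\tau,\nu$. Using \eqref{two} to absorb the error terms, we obtain for $|t|,\sigma\le1$
\begin{equation}\label{tube}
|\Delta\zeta-tX(P)|\le\sigma\quad\Longrightarrow\quad d\lesssim|t|+\sigma,\qquad|s-t|+a\lesssim\sigma+t^2 .
\end{equation}
Taking $t=0$, we see that $P$, and hence also $x$ and $X$, are Lipschitz functions of $\zeta\in\R^{n-1}$.

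\emph{Step 2: pairs with $k=0$.} Let $\delta$ be small. Cover the values of $\zeta$ at these pairs by $C\delta^{-(n-1)/2}$ balls of radius $\sqrt\delta$. In each ball $X$ is within $C\sqrt\delta$ of a constant vector. Cover the ball by $C\delta^{-(n-2)/2}$ cylinders of radius $\delta$ parallel to that vector. For two pairs in the same ball and cylinder, \eqref{tube} applies with $|t|\lesssim\sqrt\delta$ and $\sigma\lesssim\delta$. As $k=0$, \eqref{expand} gives $|\Delta x|\lesssim a+d^2\lesssim\delta$. So the corresponding points $x$ are covered by $C\delta^{-(n-3/2)}$ sets of diameter $C\delta$.

\emph{Step 3: pairs with $k\ne0$.} We may assume that $|k|\ge c>0$ in our neighbourhood. Extend $X$ to a bounded Lipschitz vector field on $\R^{n-1}$, with flow $\Theta_t$. Let $G_\delta$ be the closed $\delta$-neighbourhood of the set of values of $\zeta$. Fix a small $t_0>0$, independent of $\delta$. For $\zeta_0\in\R^{n-1}$ let
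\[
I=\{t\in[0,t_0]:\ \Theta_t\zeta_0\in G_\delta\}.
\]
Suppose that $t_-<t<t_+$ belong to $I$, and that $l=t_+-t_-\ge\sqrt\delta$. Choose pairs $P_-,P,P_+$ whose values of $\zeta$ are within $2\delta$ of the corresponding points of the orbit. Any two of them satisfy the hypothesis of \eqref{tube}, with the time difference as parameter and $\sigma\lesssim l^2$. So $d\lesssim l$ and $a\lesssim l^2$ for any two of them, and by \eqref{two} all values of $E$ among them are $O(l^4)$.

Let $\Delta_\pm x$, $\Delta_\pm y$, $s_\pm$ refer to the increments from $P$ to $P_\pm$. Then $s_\pm=t_\pm-t+O(l^2)$. The definition of $E$ gives the identity
\[
\Delta_-y\cdot\Delta_+x=E(P_-,P)+E(P,P_+)-E(P_-,P_+)=O(l^4).
\]
On the other hand, by \eqref{expand},
\[
\Delta_-y\cdot\Delta_+x=\tfrac12rk^2s_-s_+(s_+-s_-)+O(l^4).
\]
Hence $(t-t_-)(t_+-t)\,l\lesssim l^4$, that is,
\[
\min\{t-t_-,\ t_+-t\}\le C_1l^2 .
\]

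Thus the part of $I$ in any closed interval of length $l$ is covered by two intervals of length at most $\max\{C_1l^2,\sqrt\delta\}$. Take $t_0\le1/(2C_1)$ and iterate, leaving intervals of length at most $\sqrt\delta$ unchanged. After $j$ steps $I$ is covered by $2^j$ intervals of length at most $\max\{2^{-2^j}/C_1,\sqrt\delta\}$. Therefore $|I|\lesssim\sqrt\delta\,|\log\delta|$, uniformly in $\zeta_0$.

The maps $\Theta_t$, $0\le t\le t_0$, are uniformly bi-Lipschitz, and $I$ is empty for $\zeta_0$ outside a bounded set. By Fubini's theorem,
\[
|G_\delta|\lesssim\int_0^{t_0}|\Theta_t^{-1}G_\delta|\,dt\lesssim\sqrt\delta\,|\log\delta| .
\]
So the set of values of $\zeta$ has dimension at most $(n-1)-\frac12$. The same holds for its Lipschitz image in the $x$ variable.
\end{proof}

\subsection{Points where the criterion fails}

\begin{lemma}\label{sard}
Let $\Phi$ be a convex function on $\R^N$. Let $\Xi$ be the set of $\xi\in\R^N$ with the following property. There are $\eta\in\R^N$ with $\xi\in\p\Phi(\eta)$, and $c>0$, such that for arbitrarily small $h$ some convex body $P=-P$ satisfies
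\begin{equation}\label{body}
B_{c\sqrt h}\subset P\subset B_1,\quad|P|\ge ch^{\frac N2-\frac16},\quad\Phi(\eta+p)\le\Phi(\eta)+\xi\cdot p+h\ \ \text{for }p\in P.
\end{equation}
Then $\dimH\Xi\le N-\frac12$.
\end{lemma}

\begin{proof}
By a countable decomposition we may fix $c$ and a bound for $|\eta|$, and consider only dyadic $h$. For given $h$, choose among all triples $(\eta,\xi,P)$ satisfying \eqref{body} a maximal family for which the sets $\eta+\frac12P$ are disjoint. The family is finite, and $\sum|P|\le C$.

Let $(\eta_1,\xi_1,P_1)$ be any triple. By maximality there is a selected triple $(\eta,\xi,P)$ and a point $\eta_*=\eta+\frac12p=\eta_1+\frac12p_1$ with $p\in P$, $p_1\in P_1$. We claim that
\begin{equation}\label{polar}
\xi_1\in\xi+11hP^*,
\end{equation}
where $P^*$ is the polar body of $P$. We use the fact that if a convex function takes values in $[0,b]$ on $\bar\eta+P$, then its subgradients at $\bar\eta$ lie in $bP^*$.

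Choose $\xi_*\in\p\Phi(\eta_*)$. Let $\Phi_*\ge0$ be $\Phi$ minus the supporting affine function at $\eta_*$ with this slope. Since $\eta_*+\frac12P\subset\eta+P$, we have $\xi_*-\xi\in2hP^*$, and therefore $\Phi_*\le2h$ on $\eta_*+\frac12P$. In the same way $\xi_*-\xi_1\in2hP_1^*$, and therefore $\Phi_*(\eta_1-p_1)\le4h$. As $\eta_1=\frac23\eta_*+\frac13(\eta_1-p_1)$, convexity gives $\Phi_*\le3h$ on $\eta_1+\frac13P$. So $\xi_1-\xi_*\in9hP^*$, and \eqref{polar} follows.

For a selected $P$ put $J=h^{-N/2}|P|\ge ch^{-1/6}$. Since $P\supset B_{c\sqrt h}$, we have $\diam P\lesssim J\sqrt h$. Thus $hP^*$ contains a ball of radius $b\approx\sqrt h/J$. Its volume is at most $Ch^N/|P|=C|P|J^{-2}$. So $11hP^*$ is covered by $C|P|J^{-2}b^{-N}$ balls of radius $b$. For $0<s<\frac12$, the sum of $b^{N-s}$ over all these balls and all selected triples is at most
\[
C\sum|P|\,J^{s-2}h^{-s/2}\le Ch^{(1-2s)/3}.
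\]
This is summable over dyadic $h$, and each point under consideration is covered for infinitely many $h$. Hence $\mathcal H^{N-s}(\Xi)=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Cover $\Om$ by the interiors of countably many closed balls $B\subset\Om$, and fix one of them. Let $x_0\in\F\cap B^\circ$ be an oblique point at which \eqref{crit} fails. The segment $[x_0,y_0]$ crosses the separating hyperplane at $(\eta,0)=(1-t)x_0+ty_0$, with $0<t<1$.

The function $v(y)-x_0\cdot y+\frac12|x_0|^2$ is convex and nonnegative, and vanishes on this segment. It is at most $h$ on $y_0+M_h$, and also on $\overline B_{\sqrt h}(x_0)$, because $v\le\frac12|y|^2$. With $c=\frac12\min\{t,1-t\}$, the convex hull of these two sets contains
\[
(\eta,0)+\sigma(y_0-x_0)+c\big(M_h+\overline B_{\sqrt h}\big)\quad\text{for all }|\sigma|\le c .
\]
For small $h$ it therefore contains $(\eta+cQ_h)\times\{0\}$. So $x_0'$ belongs to the set $\Xi$ of Lemma \ref{sard} for $\Phi=v(\cdot,0)$ and $N=n-1$, with $P=cQ_h$. Since $\F$ is locally a Lipschitz graph over $x'$, such points $x_0$ form a set of dimension at most $n-\frac32$.

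By Proposition \ref{nonoblique}, every point of $\F$ outside a set of dimension at most $n-\frac32$ is therefore oblique and satisfies \eqref{crit}. By Propositions \ref{criterion} and \ref{flat}, each such point has an open neighbourhood in $\F$ with the required regularity. Let $\Sigma$ be the complement of the union of these neighbourhoods.
\end{proof}

\section{Proof of sharpness}\label{S6}

We first construct the example in the plane, by the partial Legendre transform. We perturb the harmonic function $\frac12ts^2-\frac16t^3$. It corresponds to a familiar explicit solution (compare \cite{MR,RS}) whose gradient collapses a concave boundary arc to a point. After the perturbation, the tangential derivative of the map vanishes exactly on a Cantor set. For earlier examples of singularities caused by concave boundaries, see \cite{J,MO}.

\begin{proof}[Proof of Theorem \ref{sharp}]
\emph{Step 1: the boundary curves.} Fix $q\in[0,1)$ and a small $s_0>0$. Construct a Cantor set $K\subset[0,s_0]$ by removing, at step $j\ge1$, the middle fraction $(j+1)^{-2}$ of each remaining interval. Then $|K|>0$, and any two points $s,\bar s\in K$ enclose a complementary interval of length at least $c|s-\bar s|/\log^2|s-\bar s|$.

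Let $D(s)\approx\dist(s,K)$ be a regularised distance \cite[Chapter VI]{St}. It is smooth off $K$, with $|D^{(j)}|\le C_jD^{1-j}$. For $|s|\le3s_0$ put
\[
\omega=D^q\ \text{ if }q>0,\qquad\omega=1/|\log D|\ \text{ if }q=0,\qquad a=D\omega .
\]
Then $a\in C^1$, $a=a'=0$ on $K$, and $|a^{(j)}|\le C_j\omega D^{1-j}$ off $K$.

Let $y(s)=(s,-\frac12s^2)$, and define $x(s)=(\xi(s),\tau(s))$ by
\begin{equation}\label{ode}
\dot y\cdot\dot x=a,\qquad(y+e_2-x)\cdot\dot x=0,\qquad x(0)=0.
\end{equation}
This system has the form $\dot x=a(s)G(s,x)$, with $G$ smooth and $G(0,0)=e_1$. So $x\in C^2$, $\dot\xi\approx a$, $|\dot\tau|\lesssim a$ and $|\ddot\tau|\lesssim\omega$. In particular $\xi$ is strictly increasing. The curve $x(s)$ is a $C^1$ graph over the first coordinate, with slope
\[
-\frac{s-\xi}{1-\frac12s^2-\tau}.
\]
The derivative of this slope with respect to $s$ is close to $-1$, whereas $|\xi(\bar s)-\xi(s)|=o(|\bar s-s|^2)$ as $\bar s\to s\in K$. So the graph is not $C^{1,1/2}$ near any point of $x(K)$.

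Integrating $a$ over a complementary interval gives $|\xi(s)-\xi(\bar s)|\ge c_\eta|s-\bar s|^{2+q+\eta}$ for $s,\bar s\in K$ and every $\eta>0$. Since $\dimH K=1$,
\begin{equation}\label{dimK}
\dimH x(K)\ge\frac1{2+q}.
\end{equation}
It remains to realise this curve as a free boundary.

\emph{Step 2: the potential.} Let $\chi$ be smooth, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. For $\sigma=t-\tau(s)\in[0,1]$ define
\[
R(s,\sigma)=\frac{\sigma^3}6+\frac{a\sigma^2}2\chi\Big(\frac\sigma D\Big),\qquad W(s,t)=\int_0^s\big(\xi(r)-r\tau(r)\big)dr+\frac{ts^2}2-R(s,\sigma),
\]
the second term of $R$ being zero for $s\in K$. Then $W$ is $C^2$, and it is smooth for $s\notin K$. By \eqref{ode},
\[
-W_{tt}=R_{\sigma\sigma},\qquad W_{ss}=a+\sigma-\big(R_{ss}-2\dot\tau R_{s\sigma}+\dot\tau^2R_{\sigma\sigma}-\ddot\tau R_\sigma\big).
\]
We have $|R_{ss}|+|R_{s\sigma}|\lesssim\omega\sigma$ and $|R_\sigma|\lesssim\sigma$. Also $R_{\sigma\sigma}=\sigma+a$ for $\sigma\le D$, while $a\le\omega\sigma$ for $\sigma\ge D$. Hence
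\begin{equation}\label{WW}
W_{ss}=(a+\sigma)(1+O(\omega)),\qquad-W_{tt}=(a+\sigma)(1+O(\omega)).
\end{equation}
So $g_0=-W_{ss}/W_{tt}$ extends to a positive continuous function, equal to $1$ for $s\in K$.

If $q>0$, then $|g_0-1|\lesssim D^q$, and $|\nabla g_0|\lesssim D^{-N}$ for some $N\ge1$. These two bounds imply that $g_0$ is H\"older continuous: for two points at distance $r$, use the first if $D\lesssim r^{1/(2N)}$ at both, and the second otherwise. The same argument shows that $D^2W$ is H\"older continuous.

By \eqref{WW}, the map $(s,t)\mapsto y=(s,-W_t)=(s,-\frac12s^2+R_\sigma)$ is injective, with $C^{1/2}$ inverse. Its image contains the part of the rectangle $Q=\{|y_1|<2s_0,\ |y_2|<s_0\}$ lying on or above the parabola $y(s)$. There we set $v=W+ty_2$. Then $Dv=(W_s,t)$, and in particular $Dv(y(s))=x(s)$. Strictly above the parabola, $D^2v>0$ and $\det D^2v=g_0$.

Below the parabola we use the coordinates $Z(s,r)=y(s)-r(y(s)+e_2-x(s))$, $r\ge0$, and set $v(Z)=v(y(s))+x(s)\cdot(Z-y(s))$. By \eqref{ode}, $Dv(Z)=x(s)$. So $D^2v$ annihilates $Z_r$, and $Z_s\cdot D^2v\,Z_s=(1-r)a+r|\dot x|^2\ge0$. Thus $v\in C^1(Q)$. It is convex, since a line meets the parabola at most twice.

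Let $H=(y+e_2)\cdot Dv-v-\frac12|Dv|^2$. By \eqref{ode}, $H=0$ on the parabola. Above it, at fixed $s$,
\[
\p_tH=(s-W_s)W_{st}+1+y_2-t>0
\]
if $s_0$ is small. So $H>0$ above the parabola.

\emph{Step 3: the domains.} Let $I=[-s_0,\frac32s_0]$. Choose a smooth Jordan domain $V\Subset Q$ above the parabola, whose boundary meets the parabola exactly in $y(I)$. The set $\p V\setminus y(I)$ meets the strip $\{0\le y_1\le s_0\}$ in a compact set strictly above the parabola. Using a cut-off function, replace $v$ near this compact set by a mollification which is close to it in $C^2$. This preserves convexity, the inequalities $D^2v>0$ and $H>0$, and the continuity or H\"older continuity of $g_0=\det D^2v$. Now $v|_{\overline V}$ is smooth, with positive definite Hessian, near every point of $\p V\setminus y(K)$.

If $Dv$ takes the same value at two points of $\overline V$, it is constant on the segment joining them. Both points then lie on the parabola, which is impossible as $\xi$ is strictly increasing. So $U=Dv(V)$ is a Jordan domain. Its boundary contains $x(I)$ and is smooth away from $x(K)$. Let
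\[
\Phi(x)=\max_{y\in\overline V}\{x\cdot(y+e_2)-v(y)\}-\tfrac12|x|^2 .
\]
By convexity $\Phi(Dv(y))=H(y)$ on $\overline V$, and $\Phi$ is strictly increasing in $x_2$ for $x_2<\frac12$. Hence $\Phi>0$ in $U$, $\Phi=0$ on $x(I)$, and $\Phi<0$ below this arc.

Choose an open interval $I'$ with $K\subset I'$ and $\overline{I'}$ in the interior of $I$. Replace the arc $x(I')$ of $\p U$ by a smooth graph which lies strictly below it and joins the rest of $\p U$ smoothly. The resulting curve bounds a smooth domain $\Om\supset U$, with $\p U\cap\Om=x(I')$. Put
\[
\Om^*=V+e_2,\qquad f=1,\qquad g(y+e_2)=g_0(y),\qquad m=|U|=\int_{\Om^*}g.
\]
The line $\{x_2=\frac12\}$ separates the two domains. Consider the plan which sends $Dv(y)$ to $y+e_2$. It satisfies the optimality conditions of \S\ref{S2} with
\[
\varphi=\Phi^+,\qquad\psi(y+e_2)=\lambda+v(y)-\tfrac12|y+e_2|^2
\]
and $\lambda$ large. So it is the optimal plan, and $\F=x(I')$.

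\emph{Step 4: higher dimensions.} For $n\ge3$, translate the planar example into the half-plane where the first coordinate is positive, and pull back the domains by $\mathcal P(x)=(|x'|,x_n)$. Use the densities $|x'|^{2-n}f(\mathcal Px)$ and $|y'|^{2-n}g(\mathcal Py)$, and apply the planar map in each meridian half-plane. We have $|x-y|\ge|\mathcal Px-\mathcal Py|$, with equality on such half-planes. So $\varphi\circ\mathcal P$ and $\psi\circ\mathcal P$ show that this plan is optimal for its mass.

The free boundary fails to be $C^{1,1/2}$ near each point of a set which is bi-Lipschitz equivalent to $x(K)\times\mathbb S^{n-2}$. By \eqref{dimK}, for every $n\ge2$ we obtain a singular set of dimension at least $n-2+\frac1{2+q}$. For $q=0$ the densities are continuous, and the dimension is exactly $n-\frac32$ by Theorem \ref{main}. For small $q>0$ they are H\"older continuous, which gives the second statement.
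\end{proof}

\end{document}
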